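\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sU}{\mathsf U}
\newcommand{\sR}{\mathsf R}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\sY}{\mathsf Y}
\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\cW}{\mathcal W}
\def\ER{Erd\H{o}s-R\'enyi\ }
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{DEF}[thm]{Definition}
\numberwithin{equation}{section}

\title{Detecting Correlation Efficiently in Random Graphs with Arbitrary Degree Distribution: A Sharp Threshold and an Unconditional Barrier}
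\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider two unlabeled graphs subsampled with probability $s$ from a common configuration model whose degree distribution $D$ has finite mean. For every such $D$ we identify an explicit threshold $s_*(D)$ for distinguishing this pair from two independent graphs. Above $s_*(D)$, a test running in time $n^{1+o(1)}$ succeeds with probability $1-o(1)$. Below $s_*(D)$, polynomials of degree $n^c$ fail. We also prove a lower bound that needs no conjecture: below $s_*(D)$, two computationally unbounded parties holding one graph each must exchange $n^c$ bits, whereas above it a constant number of bits gives any fixed accuracy.

The threshold is the point where a sum over trees, weighted by the singular values of binomial thinning, diverges. It equals Otter's threshold $\sqrt\alpha\approx0.582$ for Poisson degrees, is strictly smaller for every genuinely mixed Poisson law, can be arbitrarily close to $0$, and equals $1$ for regular graphs.
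\end{abstract}

\tableofcontents

\section{Introduction}

Graph matching asks for a vertex correspondence under which two graphs share as many edges as possible. In its statistical form one observes two noisy copies of a random graph \cite{PG11}. The most basic task is then \emph{correlation detection}: decide whether two unlabeled graphs have a common source.

For sparse \ER graphs this task has a well-known computational threshold. Counting trees succeeds when the subsampling probability exceeds $\sqrt\alpha$, where $\alpha\approx0.338$ is Otter's constant \cite{MWXY24}, and low-degree polynomials fail below it \cite{DDL23}. Chen, Ding, Gong and Li \cite{CDGL25} asked how additional structure affects this threshold, and which models lie in the \emph{algorithmic universality class} of the \ER model. They showed that two communities above the Kesten-Stigum bound lower the threshold by a small positive amount.

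Two basic points have remained open. First, both of these models have Poisson degrees, while the most visible structure in a real network is its degree distribution. To our knowledge, no sharp computational threshold was known for any other degree distribution. Second, the evidence for hardness below Otter's threshold relies on the low-degree conjecture, which has counterexamples \cite{BHJK25}. In this paper we find the threshold for every degree distribution, and we show that it is an unconditional barrier for a large class of algorithms.

\begin{DEF}[Correlated configuration model]
Let $D$ be a random nonnegative integer with $0<\E D<\infty$, let $s\in(0,1)$, and let $n$ be even. Draw $d_1,\ldots,d_n$ i.i.d.\ as $D$, conditioned on an even sum. Give vertex $i$ exactly $d_i$ half-edges, and match all half-edges uniformly to obtain a multigraph $G$. Form $A$ and $B$ by keeping each edge of $G$ with probability $s$, independently for the two graphs, and relabel the vertices of $B$ by a uniform permutation. We denote by $\Pb$ the law of $(A,B)$, by $\Qb_1$ the law of $A$, and we let $\Qb=\Qb_1\otimes\Qb_1$.
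\end{DEF}

Our goal is to test $\Pb$ against $\Qb$. Write $(d)_q=d(d-1)\cdots(d-q+1)$ and $\beta_q=\E(D)_q$.

\begin{DEF}[The threshold]\label{def-threshold}
For $q\ge0$ with $0<\beta_q<\infty$, let $D_q$ have law $\Pr(D_q=d)=(d+q)_q\Pr(D=d+q)/\beta_q$, and let $X_q\sim\Bin(D_q,s)$. Define the thinning operator
\[
\sT_q:L^2(X_q)\to L^2(D_q),\qquad \sT_qg(d)=\E\, g(\Bin(d,s)).
\]
Let $1=r_{q,0}\ge r_{q,1}\ge\cdots$ be the min-max eigenvalues of $\sT_q^*\sT_q$, padded with zeros. If $\beta_q\in\{0,\infty\}$, set all $r_{q,j}=0$.

A \emph{marked tree} $\bT$ is an isomorphism class of finite trees with at least one edge and an integer mark $j(v)\ge0$ at each vertex, where $j(v)\ge1$ at the leaves. Define
\[
w(\bT)=s^{|E(\bT)|}\prod_{v}r_{\deg v,\,j(v)},\qquad \Phi(s)=\sum_{\bT}w(\bT)^2,\qquad s_*=\sup\{s:\Phi(s)<\infty\},
\]
with $\sup\emptyset=0$.
\end{DEF}

Thinning at a lower rate factors through thinning at a higher rate, so $r_{q,j}$ and $\Phi$ are nondecreasing in $s$. In a \emph{protocol}, one party holds $A$ and the other holds $B$. They have shared randomness and unlimited computing power, and they exchange bits in any number of rounds before accepting or rejecting.

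\begin{thm}\label{MAIN}
Let $D$ be any degree distribution with $0<\E D<\infty$.
\begin{enumerate}
\item[(1)] Suppose $s>s_*$. For every $\epsilon>0$ there is a linear-time test whose two error probabilities sum to at most $\epsilon$ for large $n$. It can be run as a protocol with $O(1)$ bits. Letting $\epsilon\to0$ slowly gives error $o(1)$ in time $n^{1+o(1)}$.
\item[(2)] Suppose $s<s_*$. There are constants $c,C>0$ and probability measures $\Pb'\le C\,\Pb$ such that, for large $n$,
\[
|\E_{\Pb'}f|\le C\sqrt{\E_\Qb f^2}
\]
for all polynomials $f$ of degree at most $n^c$ in the entries of $A$ and $B$. In particular, no such polynomial satisfies $\mathrm{Var}_\Pb f+\mathrm{Var}_\Qb f=o((\E_\Pb f-\E_\Qb f)^2)$.
\item[(3)] Suppose $s<s_*$. There is $c>0$ such that, for every sequence of protocols exchanging at most $n^c$ bits, $\Qb(\text{accept})\to0$ implies $\Pb(\text{accept})\to0$.
\end{enumerate}
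\end{thm}

\begin{remark}
Item (3) covers every method that computes an $n^c$-bit summary of each graph and compares the two summaries, however they are computed. Subgraph counts, spectra and learned embeddings of that size are examples. It also covers streaming algorithms that read $A$ and then $B$, when memory times number of passes is at most $n^c/2$. The barrier is not statistical: exhaustive search succeeds whenever $s^2\beta_2>\beta_1$ (Proposition~\ref{prop-gap}).
\end{remark}

\begin{remark}
Item (3) also applies to two subsamples of $\mathcal G(n,\lambda/n)$ with $s<\sqrt\alpha$, and appears to be new there. Take $D$ Poisson with mean $\lambda$, and let the protocol reject unless both graphs are simple. Given its number of edges, each of $G,A,B$ has i.i.d.\ uniform endpoints. For typical edge counts it is therefore simple with probability bounded below, and it is then a uniform simple graph. In both models the edge counts obey local limit theorems at scale $\sqrt n$ with the same centers. Thus $\Qb$ restricted to simple pairs is contiguous to the \ER null, and the correlated \ER law is contiguous to $\Pb$.
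\end{remark}

\subsection{Other related works}

\textbf{Correlated \ER graphs.} The statistical detection threshold was studied in \cite{WXY23,DD23} and determined at constant degree in \cite{Feng25}. Tree counts were introduced for detection in \cite{MWXY24} and for matching in \cite{MWXY23}; our test extends the former. Ganassali, Massouli\'e and Semerjian \cite{GMS24} diagonalized the likelihood ratio of correlated Poisson Galton-Watson trees in a basis indexed by trees, and Definition~\ref{def-threshold} is the analogue of their spectrum for general degrees. The lower bound of \cite{DDL23}, extended to recovery in \cite{Li25}, reaches degree $\exp(o(\sqrt{\log n}))$ when the average degree is constant.

\textbf{Structured models.} Correlated block models are treated in \cite{CDGL24,CDGL25}, and geometric graphs in \cite{HJLL26}. For heterogeneous degrees, \cite{YXL21} gives a seeded algorithm for power-law graphs, and \cite{Vas26} gives the statistical alignment threshold for Chung-Lu graphs.

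\textbf{Lower bound techniques.} The low-degree framework is described in \cite{Hop18}. Almost orthonormal bases of invariant polynomials appear in \cite{KMW24,CGGV25}, and \cite{Yu26} analyzes polynomial threshold functions on random regular graphs. Using the decay of high-degree components under noise to bound communication is classical on product spaces; see for instance \cite{GKK07}. The communication cost of estimating correlation between aligned samples is found in \cite{HLPS19}. Our Lemma~\ref{lem-matching} adapts the local-to-global argument of \cite{KO20,AL20}.

\subsection{Key challenges and innovations}

The formula for $s_*$ has a simple explanation. Count the copies of a tree, weighting each vertex $v$ by an eigenfunction of $\sT_q^*\sT_q$, with $q=\deg v$, evaluated at the number of its other edges. An unweighted leaf can be summed out, so leaves carry nonconstant eigenfunctions. These counts are asymptotically independent Gaussians, and the counts in $A$ and $B$ have correlation $w(\bT)$. The difficulty is to prove that nothing else helps.

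The first obstacle is that $\Qb$ is not a product measure and the parent degrees are hidden, so no orthogonal basis is available. Approximate orthogonality comes with additive errors $n^{-c}$, which swamp the weight of any tree with $\omega(\log n)$ edges. We therefore use it only to compare norms, where a constant factor is harmless. The action of subsampling is handled algebraically. We delete one edge at a time and follow the coefficients of a polynomial in a norm that already contains the weights $w$.

The second obstacle is that independent subsampling makes the number of edges fluctuate twice as much, in variance, as a vertex-by-vertex calculation predicts. We replace it by a hypergeometric subsampling, for which the offending term cancels exactly.

The third obstacle is the passage from polynomials to protocols. We show that, after a little additional subsampling, every bounded function of a configuration model is within $e^{-n^c}$ of a low-degree polynomial.

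\subsection{Discussions and perspectives}

\underline{Polynomial-time hardness.} Item (2) is evidence for hardness against all polynomial-time algorithms, not a proof of it. Item (3) is a proof, but only for algorithms with limited communication between the two graphs. We do not optimize $c$ or treat $s=s_*$.

\underline{The statistical threshold.} We expect it to be $\min\{s_*,\sqrt{\beta_1/\beta_2}\}$, as in the Poisson case \cite{Feng25}. We prove only the upper bound.

\underline{Recovery and communities.} We do not treat recovery of the matching, and our model has no communities. The conjecture in \cite{CDGL25} on the exact threshold for block models is not addressed here.

\subsection{Notation and paper organization}

Let $b_s(d,a)=\Pr(\Bin(d,s)=a)$. Constants $c,C>0$ do not depend on $n$ and may change from line to line. The number of edges of the multigraph under consideration is $m$. An event is \emph{negligible} if its probability is at most $\exp(-n^{1/20})$.

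Section~\ref{sec-main} evaluates the threshold and states the main estimate. Section~\ref{sec-alg} analyzes the test, Section~\ref{sec-low} proves the main estimate, and Section~\ref{sec-comm} treats protocols. Supplementary proofs are in the appendix.

\section{Main results and discussions}\label{sec-main}

\subsection{The value of the threshold}

\begin{proposition}\label{prop-examples}
\begin{enumerate}
\item[(1)] If $D$ is Poisson, then $r_{q,j}=s^j$ and $s_*=\sqrt\alpha$.
\item[(2)] If $D$ is Poisson with a random mean $\theta$ that is not constant on $\{\theta>0\}$, then $s_*<\sqrt\alpha$.
\item[(3)] If $D$ is negative binomial with $\mathrm{Var}(D)/\E D=v$, then $r_{q,j}=(\frac{sv}{1-s+sv})^j$. Thus $s_*$ depends only on $v$, and $s_*\sim(\frac{2}{ev})^{1/3}$ as $v\to\infty$.
\item[(4)] If $D$ is constant, then $s_*=1$. If $D_1$ is not constant and $\Pr(D\ge3)>0$, then $s_*<1$.
\end{enumerate}
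\end{proposition}

Item (2) concerns the degree laws of Chung-Lu graphs. In contrast to communities, which must exceed the Kesten-Stigum bound to help \cite{CDGL24,CDGL25}, any heterogeneity of the weights breaks Otter's threshold.

\begin{proposition}\label{prop-gap}
If $s^2\beta_2>\beta_1$, then some test has error $o(1)$.
\end{proposition}

The next lemma explains why Theorem~\ref{MAIN} needs no tail assumption. In particular, power-law degrees have $s_*=0$.

\begin{lemma}\label{lem-regular}
If $s<s_*$, then $\sum_jr_{0,j}^2<\infty$, $r_{0,1}<1$, all moments of $D$ are finite, and $\Pr(X_0\ge x)\le C(x+1)\Pr(X_0=x)$ for all integers $x\ge0$.
\end{lemma}

These three statements are proved in the appendix.

\subsection{On the assumptions of parameters}

For the lower bounds, fix $s<s_*$ and a sufficiently small constant $\kappa>0$. Set
\[
k=\lfloor n^\kappa\rfloor,\quad \delta=n^{-\kappa},\quad N=\lfloor n\beta_1\rfloor,\quad M_0=\lfloor sN\rfloor,\quad \Delta=\min\{d:\Pr(D>d)\le n^{-100}\}.
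\]
By Lemma~\ref{lem-regular}, $\Delta=n^{o(1)}$. We write $a\lesssim b$ for $a\le n^{O(\kappa)}b$, with an absolute constant in the exponent. Let $\nu$ and $\mu$ be the laws of $D$ and $X_0$, each conditioned to be at most $\Delta$. Since $\Pr(\Delta\le D\le n^\kappa)\ge n^{-101}$, we have
\begin{equation}\label{eq-atom}
\mu(a)\ge\exp(-n^{2\kappa})\qquad\text{for }0\le a\le\Delta.
\end{equation}

Give each vertex $\Delta$ \emph{slots}. We represent a multigraph of maximum degree at most $\Delta$ by a partial matching of the slots, chosen uniformly among its representations. Let $x_e$ indicate that the pair of slots $e$ is matched, and let $y_h$ indicate that slot $h$ is occupied. We write $x^R=\prod_{e\in R}x_e$, $y^U=\prod_{h\in U}y_h$ and $|y|=\sum_hy_h$. The set of slots of a matching $R$ is $V(R)$.

A function has \emph{size} at most $k$ if it is a linear combination of monomials $x^Ry^U$, each involving at most $k$ vertices. Every polynomial of degree at most $k/2$ in the adjacency matrix has this property. An object is \emph{invariant} if it is fixed by the group $\Gamma$ that permutes the vertices and the slots within each vertex.

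For a law $\vartheta$ on $\{0,\ldots,\Delta\}$, let $\E_\vartheta$ refer to the following experiment. Each vertex independently occupies a uniform set of slots whose size has law $\vartheta$. If $|y|$ is even, the occupied slots are matched uniformly. Conditioning on even $|y|$ gives the configuration model $\CM_\vartheta$. Define
\[
\cW_M=\{|y|\text{ is even and }||y|-M|\le n^{0.55}\}.
\]
By Hoeffding's inequality, the complement of $\cW_N$ is negligible under $\CM_\nu$, and the complement of $\cW_{M_0}$ is negligible under $\CM_\mu$.

\subsection{A modified model}

\emph{Hypergeometric subsampling} puts the $m\le N$ edges of $G$ in an urn with $N-m$ blanks, draws $M_0$ items without replacement, and keeps the edges drawn. We write $\sT^\circ f(G)$ for the expectation of $f$ on the result.

View a matching $R$ as a multigraph on $[n]$. Let $R^\circ\subset R$ be its $2$-core, and let $t(R)$ be the number of edges of $R^\circ$ minus its number of vertices. Adding an edge to $R$ increases $t(R)$ by $0$ or $1$. For a large constant $L=L(D)$, define
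\[
\Xi(G)=\sum_{Q}L^{-|Q|}n^{t(Q)/4}\prod_{e\in Q}|x_e-y^e/N|,
\]
where the sum is over matchings $Q=Q^\circ$ on at most $k$ vertices. For a constant $\xi$, let $\mathcal G_\xi$ be the event that $G$ has maximum degree at most $\Delta$, lies in $\cW_N$, and has $\Xi(G)\le\xi$.

We define a sub-probability measure $\Pb_\xi$ as follows. Restrict $G$ to $\mathcal G_\xi$, take two independent hypergeometric subsamples, and relabel them by independent uniform elements of $\Gamma$.

\begin{lemma}\label{lem-compare}
\begin{enumerate}
\item[(1)] $\CM_\mu\le C\,\Qb_1$ outside an event that is negligible under $\CM_\mu$.
\item[(2)] $\Pb_\xi\le C\,\Pb$ as measures on pairs of multigraphs.
\item[(3)] Each marginal of $\Pb_\xi$ is at most $C\,\CM_\mu$ plus a measure of negligible mass.
\end{enumerate}
\end{lemma}

The proof is in the appendix. We can now state the main estimate.

\begin{thm}\label{thm-low}
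We have $\Pr(G\notin\mathcal G_\xi)\le C/\xi+o(1)$. Moreover, let $f(A,B)$ be a linear combination of products $f_1(A)f_2(B)$ of functions of size at most $k$, and let $\|f\|$ be its norm in $L^2(\CM_\mu\otimes\CM_\mu)$. Then
\[
|\E_{\Pb_\xi}f|\le C(\xi)\|f\|.
\]
If $f$ is invariant in each argument, then also $\sup|f|\le\exp(n^{O(\kappa)})\|f\|$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{MAIN}(2)]
Let $\Pb'$ be $\Pb_\xi$ normalized, for a large fixed $\xi$. Averaging $f$ over relabelings of $A$ and $B$ preserves $\E_{\Pb'}f$ and does not increase $\E_\Qb f^2$, so we may assume $f$ is invariant. Lemma~\ref{lem-compare}(1) and the bound on $\sup|f|$ give $\|f\|^2\le C\E_\Qb f^2+o(\|f\|^2)$. The inequality now follows from Theorem~\ref{thm-low}.

For the last claim, suppose $\E_\Qb f=0$, $\E_\Pb f=1$, and both variances are $o(1)$. Then $\Pb'\le C\Pb$ gives $\E_{\Pb'}f\to1$, a contradiction.
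\end{proof}

\section{Detection above the threshold}\label{sec-alg}

Suppose $s>s_*$, so that $\Phi(s)=\infty$. Choose a finite family $\mathcal T$ of marked trees of positive weight with $\sum_{\mathcal T}w(\bT)^2>13/\epsilon$.

Finitely supported functions are dense in $L^2(X_q)$, and centered ones are dense in its centered part. By the min-max principle, for the finitely many $(q,j)$ that occur we can choose finitely supported functions $g_{q,j}$ with the following properties. They are orthonormal in $L^2(X_q)$, each $g_{1,j}$ is centered, and
\[
\langle\sT_qg_{q,i},\sT_qg_{q,j}\rangle=r'_{q,j}\1_{i=j},
\]
where $r'_{q,j}$ is as close to $r_{q,j}$ as we like. Define $w'$ using $r'$ in place of $r$. We may assume $\Sigma:=\sum_{\mathcal T}w'(\bT)^2>12/\epsilon$.

An \emph{embedding} $\phi$ of $\bT$ in $A$ is an injection of the vertices together with a choice of an edge of $A$ for each edge of $\bT$. Define
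\[
\chi_\bT(A)=\frac1{a_\bT\sqrt n}\sum_\phi\prod_vg_{\deg v,j(v)}\big(\deg_A\phi(v)-\deg v\big),\qquad
a_\bT^2=\mathrm{Aut}(\bT)\Big(\frac s{\beta_1}\Big)^{|E(\bT)|}\prod_v\beta_{\deg v}.
\]

\begin{proposition}\label{prop-clt}
Under $\Pb$, the pairs $(\chi_\bT(A),\chi_\bT(B))$ for $\bT\in\mathcal T$ converge jointly to independent pairs of standard Gaussians with correlations $w'(\bT)$.
\end{proposition}

Central limit theorems for local statistics of configuration models are known \cite{BR19}. We give a direct proof that also yields the covariance.

\begin{proof}
With high probability, no vertex with $d_i>C\log n$ contributes to any $\chi_\bT$. We may therefore insert the indicator $\1_{d_i\le C\log n}$ at each vertex, which changes the means below by $O(1/n)$. We compute the expectation of a product of $\ell$ of the statistics given the degrees. Expand it over $\ell$-tuples of embeddings in $G$, and let $V$ be the set of vertices used.

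Suppose first that each half-edge outside the embedded trees had its own independent pair of subsampling coins. The true law, in which the two halves of an edge share their coins, has density $\prod(1+\sum_{l=1}^3\zeta_l(h)\zeta_l(h'))$ with respect to this one. Here the product is over the other edges $\{h,h'\}$ of $G$ inside $V$, and the $\zeta_l$ form an orthonormal basis of centered functions of a pair of coins.

Expanding this product, we obtain a sum over multigraphs $F$, each a union of the $\ell$ trees and some \emph{extra} edges, of terms
\[
(1+o(1))\,n^{-\ell/2}(2m)^{-e(F)}\sum_{(i_v)\text{ distinct}}\ \prod_{v\in V(F)}\psi_v(d_{i_v}).
\]
Each extra edge costs a factor $O(\log^2n/n)$, so only finitely many $F$ matter. For these the functions $\psi_v$ are bounded, because the $g_{q,j}$ have finite support.

Call a leaf of $F$ \emph{free} if it lies in only one of the trees. At a free leaf, $\psi_v(d)$ is a multiple of $d\,\sT_1g_{1,j}(d-1)$ and has mean zero. By a second moment computation, the inner sum is $O_P(n^{v(F)-z/2})$ when there are $z$ free leaves.

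So a component of $F$ with $v$ vertices, $e$ edges, $z$ free leaves and $\ell'$ trees contributes the exponent $v-e-z/2-\ell'/2$. This is at most $-1/2$ if $\ell'\ge3$. It is also at most $-1/2$ if $\ell'=1$, since then either $z\ge2$ or $v\le e$. If $\ell'=2$, it is negative unless the component is a tree without free leaves. In that case both trees contain all the leaves of the component, so both coincide with it.

Hence only pairings by isomorphisms of the underlying trees survive. By the law of large numbers, an isomorphism contributes $(s/\beta_1)^{e}\prod_v\beta_{\deg v}\langle g_v,g_v'\rangle$ when both statistics belong to the same graph. It contributes $(s^2/\beta_1)^e\prod_v\beta_{\deg v}\langle\sT g_v,\sT g'_v\rangle$ otherwise. The conditional moments thus converge in probability to the stated Gaussian moments, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}(1)]
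Let $f=\sum_{\mathcal T}w'(\bT)\chi_\bT(A)\chi_\bT(B)$, and accept when $f>\Sigma/2$. The limit law of $f$ has mean $0$ and variance $\Sigma$ under $\Qb$. It has mean $\Sigma$ and variance at most $2\Sigma$ under $\Pb$. By Chebyshev's inequality, the total error is at most $12/\Sigma+o(1)$.

Only vertices of bounded degree contribute to $\chi_\bT$, so it can be computed in linear time. It suffices to communicate each $\chi_\bT(A)$ with bounded range and precision.
\end{proof}

\section{Estimation of the low-degree advantage}\label{sec-low}

This section is devoted to the proof of Theorem~\ref{thm-low}.

\subsection{Arrays and norms}

For a set $Z$ of slots, let $\mathcal H_Z$ be the span of the monomials $y^U$ such that $U\cap Z=\emptyset$ and $U\cup Z$ meets at most $k$ vertices. The form $\E_\vartheta[y^Zgg']$ on $\mathcal H_Z$ is a tensor product over vertices.

The \emph{order} of a vertex is its number of slots in $Z$. At each vertex of order $0$ or $1$ we split functions into constant and centered parts. This splits $\mathcal H_Z$ into orthogonal \emph{patterns}. In a given pattern, a vertex is \emph{active} if it has positive order or is centered; there are at most $k$ active vertices. A \emph{bare leaf} is a vertex of order $1$ that is constant. We use two weighted norms.

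The norm $|g|_{Z,\vartheta}$ is obtained from $\E_\vartheta[y^Zg^2]$ by multiplying the contribution of each pattern by $n^{1/4}$ for each bare leaf.

The norm $\|g\|_Z$ is obtained from $\E_\mu[y^Zg^2]$ by inserting an operator $\Lambda_q$ at each vertex of order $q$. To define it, identify the functions symmetric in the $\Delta-q$ free slots with functions on $\{0,\ldots,\Delta-q\}$. Their inner product is proportional to that of $L^2(X_q)$, because
\begin{equation}\label{eq-shift}
\E[(X_0)_q\,g(X_0-q)]=s^q\beta_q\,\E g(X_q).
\end{equation}
On these functions (on the centered ones if $q\le1$), $\Lambda_q$ is the compression of $\sT_q^*\sT_q$, with all eigenvalues below $\delta$ raised to $\delta$. On constants, $\Lambda_0=1$ and $\Lambda_1=n^{1/4}$. On the orthogonal complement of the symmetric functions, $\Lambda_q$ is the identity.

By interlacing, the eigenvalues of the first part are bounded by $\max(r_{q,j},\delta)$, where $j\le\Delta$, and $j\ge1$ if $q\le1$. Apart from bare leaves, $\delta\le\Lambda_q\le1$.

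\begin{lemma}\label{lem-local}
For $g\in\mathcal H_Z$ and $g_h\in\mathcal H_{Z+h}$,
\begin{align}
\Big\|\sum_{h\notin Z}y_hg_h\Big\|_Z^2&\lesssim n^{3/4}\sum_h\|g_h\|^2_{Z+h},\label{eq-release}\\
\sum_{h\notin Z}\|\partial_hg\|^2_{Z+h}&\lesssim n^{1/4}\|g\|_Z^2.\label{eq-touch}
\end{align}
The bound \eqref{eq-release} also holds for the norms $|\cdot|_{Z,\vartheta}$ with $\vartheta\in\{\mu,\nu\}$.
\end{lemma}

\begin{proof}
Multiplication by $y_h$ acts at one vertex and is an isometry for the unweighted norms. There are at most $k\Delta$ slots $h$ at vertices of positive order, and for each of them the weights cost at most $n^{1/4}/\delta$.

For any other $h$, split $g_h$ at the vertex of $h$. If $g_h$ is centered there, then so is $y_hg_h$. Each pattern receives at most $k\Delta$ such terms, so they cost $k\Delta/\delta$. If $g_h$ is constant there, the vertex is a bare leaf. Cauchy-Schwarz over all slots then costs $n\Delta$, and the weight gains $n^{-1/4}$. This proves \eqref{eq-release}.

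By Lemma~\ref{lem-regular}, occupying one more slot multiplies the $\mu$-probability of a state by at most $C\Delta^2$. Hence $\partial_h$ has unweighted norm $\lesssim1$, and the weights cost at most $n^{1/4}/\delta$. Since $\partial_h$ kills the patterns in which the vertex of $h$ is inactive, each pattern is counted at most $k\Delta$ times in \eqref{eq-touch}.
\end{proof}

An \emph{array} is a family $\varphi=(\varphi_R)$ indexed by matchings on at most $k$ vertices, with $\varphi_R\in\mathcal H_{V(R)}$. It is \emph{reduced} if, for $\vartheta=\mu$, it has no component with a bare leaf. For $p\ge0$ we write
\[
\bar x^R=\prod_{e\in R}(x_e-py^e),\qquad \ev_p\varphi=\sum_R\bar x^R\varphi_R.
\]

\subsection{Approximate orthogonality}

\begin{lemma}\label{lem-gram}
Let $(\vartheta,M)$ be $(\mu,M_0)$ or $(\nu,N)$, and let $p=1/M$. Let $S$ be a matching and $Z_0\supset V(S)$. For each matching $R$ avoiding $Z_0$, write $Z_R=Z_0\cup V(R)$ and let $\varphi_R\in\mathcal H_{Z_R}$. Then, uniformly in these data,
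\[
p^{-|S|}\,\E_\vartheta\Big[\1_{\cW_M}x^Sy^{Z_0}\Big(\sum_R\bar x^R\varphi_R\Big)^2\Big]
=\sum_Rp^{|R|}\E_\vartheta[\1_{\cW_M}y^{Z_R}\varphi_R^2]+o(1)\sum_Rp^{|R|}|\varphi_R|^2_{Z_R,\vartheta}.
\]
\end{lemma}

\begin{proof}
Condition on $y\in\cW_M$, and let $1/\tau$ be chi-square with $|y|+1$ degrees of freedom. A given matching with $j$ edges on occupied slots is present with probability $\prod_{l=1}^j(|y|-2l+1)^{-1}=\E\tau^j$. For $i,j\lesssim1$ we have
\begin{equation}\label{eq-tau}
\E\tau^i=(1+o(1))p^i,\qquad|\E\,\tau^i(\tau-p)^j|\le2p^{i+j}n^{-0.4j}.
\end{equation}
The second bound follows from $\tau-p=p\tau(M-1/\tau)$, Cauchy-Schwarz, and $\|M-1/\tau\|_{L^{2j}}=O(n^{0.55})$.

For matchings $S_1,S_2$, inclusion-exclusion gives
\[
\tau^{|S_1\cup S_2|}\1\{S_1\cup S_2\text{ is a matching}\}=\sum_{R_0\subset S_1\cap S_2}\ \sum_{Z\subset V(S_1\setminus R_0)\cap V(S_2\setminus R_0)}(-1)^{|Z|}\tau^{|S_1|+|S_2|-|R_0|}.
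\]
Expand each $\bar x^R$ and sum over $S_1,S_2$. The conditional expectation of $x^Sy^{Z_0}(\sum_R\bar x^R\varphi_R)^2$ becomes
\begin{equation}\label{eq-expansion}
\E_\tau\sum_{R_0,Z}(-1)^{|Z|}\tau^{|S|+|R_0|}y^{Z_{R_0}\cup Z}\Big(\sum_a\tau^{a_0+a_1}(\tau-p)^{a_2}\Psi_a(R_0,Z)\Big)^2.
\end{equation}
Here $a=(a_0,a_1,a_2)$ and
\[
\Psi_a(R_0,Z)=\sum_{R_1}y^{V(R_1)\setminus Z}\varphi_{R_0\cup R_1}.
\]
This last sum is over matchings $R_1$ that avoid $Z_{R_0}$, cover $Z$, and have exactly $a_i$ edges with $i$ ends outside $Z$.

Put $|a|=a_0+a_1+a_2$. Apply \eqref{eq-release} once for each of the $a_1+2a_2$ slots outside $Z$. Given these slots, there are $n^{O(\kappa)|a|}$ choices of $R_1$. Each $R$ arises from $n^{O(\kappa)|a|}$ triples $(R_0,Z,R_1)$. Therefore
\[
\sum_{R_0,Z}p^{|R_0|}\E_\vartheta[y^{Z_{R_0}\cup Z}\Psi_a^2]\le n^{O(\kappa)|a|}\,p^{-|a|}n^{\frac34(a_1+2a_2)}\sum_Rp^{|R|}|\varphi_R|^2_{Z_R,\vartheta}.
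\]
Expand the square in \eqref{eq-expansion} into terms $(a,a')$, and use \eqref{eq-tau} and Cauchy-Schwarz. Up to $n^{O(\kappa)}$, an edge of type $0$, $1$ or $2$ contributes the factor $n^{-1/2}$, $n^{-1/2+3/8}$ or $n^{-1/2+3/4-0.4}$, respectively. Each is at most $n^{-1/8}$. So the terms with $(a,a')\ne(0,0)$ sum to the stated error. The term $a=a'=0$ forces $Z=\emptyset$ and gives the main term.
\end{proof}

Define $\|\varphi\|_0^2=\sum_RM_0^{-|R|}\E_\mu[y^{V(R)}\varphi_R^2]$.

\begin{lemma}\label{lem-span}
Every invariant function $f$ of size at most $k$ equals $\ev_{1/M_0}\varphi$ for an invariant reduced array $\varphi$. Every reduced array satisfies $\|\varphi\|_0\le C\|\ev_{1/M_0}\varphi\|_{L^2(\CM_\mu)}$.
\end{lemma}

\begin{proof}
The function $f$ is a combination of $\Gamma$-averages of terms $x^R\prod_{i\in I}g_i$. Here $|I|\le k$, the set $I$ contains the vertices of $R$, and $g_i$ depends on the slots of $i$ outside $V(R)$. We may assume that $g_i$ is constant or centered at each vertex of order at most $1$. We induct on $|I|$, and then on $|R|$.

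Suppose $i$ is a bare leaf, with edge $\{h,h'\}$ and $h'$ at $i$. Average over all positions of $h'$ outside $I\setminus\{i\}$. This turns $x_{hh'}$ into a multiple of $y_h-\sum_{h''}x_{hh''}$, where $h''$ ranges over the slots of $I\setminus\{i\}$. So $|I|$ decreases. If there is no bare leaf, replace $x^R$ by $\bar x^R$. The new term is reduced, and the difference consists of terms with fewer edges. This proves the first claim.

For the second claim, apply Lemma~\ref{lem-gram} with $S=Z_0=\emptyset$. As there are no bare leaves, it suffices to show that $\E_\mu[\1_{\cW_{M_0}}y^Zg^2]\ge\frac13\E_\mu[y^Zg^2]$ for $g\in\mathcal H_Z$. By \eqref{eq-atom}, each of the $n^{O(k)}$ components of $g$ is bounded by $\exp(n^{O(\kappa)})\E_\mu[y^Zg^2]^{1/2}$. So negligible events can be ignored. Moreover $y^Zg^2$ is a sum of functions of $2k$ vertices, and $|\E_\mu(-1)^a|$ is bounded away from $1$. Hence the correlation of $y^Zg^2$ with $(-1)^{|y|}$ is exponentially small.
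\end{proof}

\subsection{The effect of subsampling}

Let $\omega(R)=(2L)^{|R|}n^{-t(R)/4}$. For $\varpi\in\{1,\omega\}$, define
\[
\|\varphi\|_\varpi^2=\sum_R\varpi(R)N^{-|R|}\|\varphi_R\|^2_{V(R)}.
\]
Arrays have a basis $(R,U)$, standing for the monomial $y^U$ in position $R$. We use the following operators on this basis.
\begin{itemize}
\item $\sR$ and $\sU$ multiply by $|R|$ and $|U|$, and $\sV=\sR+\sU$.
\item $\sJ$ sums over all ways of joining two slots of $U$ into a new edge.
\item $\sK$ sums over all ways of deleting an edge.
\item $\sW$ sums over all ways of replacing an edge $\{h,h'\}$ by $\{h,h''\}$ with $h''\in U$.
\item $\sY$ sums over ordered pairs of distinct edges $(e,e')$ and over $h\in e$, $h'\in e'$, and replaces $e,e'$ by $\{h,h'\}$.
\end{itemize}
Freed slots join $U$, so all these operators preserve $V(R)\cup U$. Note that $\ev_p=\ev_0\,e^{-p\sK}$.

\begin{proposition}\label{prop-evolution}
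For every invariant array $\varphi$ there is an invariant array $\psi$ such that
\[
\sT^\circ\ev_{1/M_0}\varphi=\ev_{1/N}(s^\sV\psi)\qquad\text{and}\qquad\|\psi\|_\varpi\le2\|\varphi\|_\varpi\quad\text{for }\varpi\in\{1,\omega\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: operator norms.} Up to constants, adding an edge multiplies $\varpi(R)N^{-|R|}$ by a factor between $n^{-5/4}$ and $n^{-1}$. Each operator above is a composition of the maps in \eqref{eq-touch} and \eqref{eq-release}, summed over $\lesssim1$ choices of an edge in the output. The numbers of uses of \eqref{eq-touch} and \eqref{eq-release} are $(2,0)$ for $\sJ$, $(0,2)$ for $\sK$ and $\sY$, and $(1,1)$ for $\sU$ and $\sW$. So, in the norm $\|\cdot\|_\varpi$,
\begin{equation}\label{eq-norms}
\|\sR\|\lesssim1,\quad\|\sJ\|\lesssim n^{-1/4},\quad\|\sU\|\lesssim n^{1/2},\quad\|\sW\|\lesssim n^{5/8},\quad\|\sK\|\lesssim n^{11/8},\quad\|\sY\|\lesssim n^{3/2}.
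\end{equation}

\emph{Step 2: commutators.} Comparing the two orders of operation on $(R,U)$ gives
\begin{gather*}
[\sK,\sR]=\sK,\qquad[\sK,\sU]=-2\sK,\qquad[\sK,\sJ]=\tbinom\sU2-\sR-\sW,\\
[\sK,\sW]=2\sK\sU-\sY,\qquad[\sK,\sY]=4\sK^2.
\end{gather*}
Consequently $\tilde\sV:=e^{p\sK}\sV e^{-p\sK}=\sV-p\sK$, and
\[
\tilde\sJ:=e^{p\sK}\sJ e^{-p\sK}=\sJ+p\Big(\tbinom\sU2-\sR-\sW\Big)+\frac{p^2}2\big(\sY-\sK(4\sU+2)\big)+2p^3\sK^2.
\]
For $p=\Theta(1/n)$, the bounds \eqref{eq-norms} give
\begin{equation}\label{eq-cancel}
\|\tilde\sJ-\tfrac p2\sU^2\|\lesssim n^{-1/8},\qquad\|\tfrac p2\tilde\sV^2-\tfrac p2\sU^2\|\lesssim n^{-1/8},\qquad\|p\tilde\sV\|\lesssim n^{-1/2},\qquad\|\tilde\sJ\|\lesssim1.
\end{equation}

\emph{Step 3: removing one item from the urn.} Let $\mathcal Nf(G)=\sum_{e\in G}(f(G)-f(G-e))$. The number of edges of $G$ meeting $V(R)\cup U$ is $|R|+|U|$ minus the number of edges inside $U$, whenever $x^Ry^U=1$. Hence $\mathcal N\ev_0=\ev_0(\sV-\sJ)$.

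Put $f_{M_0}=\ev_{1/M_0}\varphi$ and $f_M=(I-\mathcal N/M)f_{M-1}$. The operator $I-\mathcal N/M$ averages over the removal of one uniform item from an urn of size $M$. So $f_N=\sT^\circ f_{M_0}$ on graphs with $m\le N$.

Let $p=1/M$. Since $\sK$ raises $\sV$ by one, $e^{-\sK/(M-1)}=(1-p)^{-\sV}e^{-p\sK}(1-p)^\sV$. Therefore $f_M=\ev_{1/M}\varphi_M$, where $\varphi_{M_0}=\varphi$ and
\[
\varphi_M=\mathsf B_M(1-p)^\sV\varphi_{M-1},\qquad\mathsf B_M=(I-p\tilde\sV+p\tilde\sJ)(1-p)^{-\tilde\sV}.
\]
By Taylor expansion and \eqref{eq-cancel}, $\mathsf B_M=I+p\tilde\sJ-\frac{p^2}2\tilde\sV^2+O(n^{-3/2+O(\kappa)})$. The two terms in $\sU^2$ cancel, so $\|\mathsf B_M-I\|\lesssim n^{-9/8}$.

\emph{Step 4: iteration.} Put $a=M/(sN)$ and $\psi_M=a^\sV\varphi_M$. Then $\psi_M=a^\sV\mathsf B_Ma^{-\sV}\psi_{M-1}$. This conjugation multiplies $\sJ,\sK,\sY$ by $a^{\pm1}=\Theta(1)$ and fixes $\sR,\sU,\sW$, so the bound of Step 3 is unaffected. There are $O(n)$ steps, and $\|(M_0/sN)^\sV\|=1+o(1)$. Thus $\psi=\psi_N$ has the required properties.
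\end{proof}

\begin{lemma}\label{lem-transfer}
For every invariant array $\psi$,
\[
\sum_R\varpi(R)N^{-|R|}\,|(s^\sV\psi)_R|^2_{V(R),\nu}\le2\|\psi\|_\varpi^2.
\]
\end{lemma}

\begin{proof}
We have $(s^\sV\psi)_R(y)=s^{|R|}\psi_R(sy)$, and $\psi_R$ is symmetric in the free slots of each vertex. At a vertex of order $q$, the substitution $y\mapsto sy$ acts as $\sT_q$. We claim that the squared one-vertex norms satisfy
\[
|\sT_qg|_\nu^2\le(1+n^{-2})s^{-q}\|g\|^2.
\]
Taking the tensor product over the $n$ vertices then proves the lemma, since the orders sum to $2|R|$.

For $q\ge2$, extend $g$ by zero, use \eqref{eq-shift}, and drop the restriction $D\le\Delta$ on the left. For $q\le1$, write $g=g_0+g_1$ with $g_0$ constant and $g_1$ centered, and extend only $g_1$ by zero. Then $\sT_qg_1$ is centered under $D_q$, and the same argument bounds the unweighted norm. The truncation removes mass $O(n^{-40})$ from $D_1$. So for $q=1$ the truncated mean of $\sT_1g$ is $g_0+O(n^{-20})\|g_1\|_{L^2(X_1)}$. This controls the bare-leaf term, since $\Lambda_1\ge\delta$.
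\end{proof}

\subsection{Truncation}

\begin{lemma}\label{lem-truncate}
For $L$ large, $\E_\nu[\1_{\cW_N}\Xi]\le C$. Moreover, for $\varpi\in\{1,\omega\}$ and every array $\psi$,
\[
\E\big[\1_{\mathcal G_\xi}(\ev_{1/N}\psi)^2\big]\le C(\xi)\sum_R\varpi(R)N^{-|R|}|\psi_R|^2_{V(R),\nu}.
\]
\end{lemma}

\begin{proof}
Let $p=1/N$. We will use the bound
\begin{equation}\label{eq-abs}
|\bar x^Q|\le\sum_{S\subset Q}p^{|Q\setminus S|}x^Sy^{V(Q)}.
\end{equation}
It gives $\E_\nu[\1_{\cW_N}|\bar x^Q|]\le2(2p)^{|Q|}\E_\nu y^{V(Q)}$.

Fix an unlabeled multigraph with minimum degree at least $2$, with $e$ edges and $v=e-t$ vertices. Since $\E_\nu(D)_q\le C\Delta^{q-2}$ for $q\ge2$, the sum of $\E_\nu y^{V(Q)}$ over its realizations $Q$ is at most $(Cn)^v\Delta^{2t}$. There are at most $2^e(Ct)^{6t}$ such multigraphs. Indeed, one chooses the kernel, which has at most $3t$ edges, and then the lengths of the paths and cycles. Hence
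\[
\E_\nu[\1_{\cW_N}\Xi]\le2\sum_{e,t\ge0}(C/L)^en^{(-3/4+O(\kappa))t}=O(1).
\]

Since $n$ is even, the degree sum is even with probability at least $1/2$. So the law of $G$ on $\mathcal G_\xi$ is at most twice that given by $\E_\nu$. The case $\varpi=1$ now follows from Lemma~\ref{lem-gram}.

For $\varpi=\omega$, write $\ev_p\psi=\sum_Q\bar x^QF_Q$ with $F_Q=\sum_{R:R^\circ=Q}\bar x^{R\setminus Q}\psi_R$. By Cauchy-Schwarz,
\[
(\ev_p\psi)^2\le\Xi\cdot\sum_QL^{|Q|}n^{-t(Q)/4}|\bar x^Q|F_Q^2.
\]
By \eqref{eq-abs} and Lemma~\ref{lem-gram} with $Z_0=V(Q)$,
\[
\E_\nu[\1_{\cW_N}|\bar x^Q|F_Q^2]\le2^{|Q|+1}\sum_{R:R^\circ=Q}p^{|R|}|\psi_R|^2_{V(R),\nu}.
\]
Since $\Xi\le\xi$ on $\mathcal G_\xi$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-low}}

The bound on $\Pr(G\notin\mathcal G_\xi)$ follows from Lemma~\ref{lem-truncate} and Markov's inequality. For the other claims we may average over $\Gamma\times\Gamma$ and assume that $f$ is invariant.

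Choose an eigenbasis of each $\Lambda_q$ on symmetric functions, take tensor products, and sum over $\Gamma$-orbits. This gives a $\|\cdot\|_0$-orthonormal basis $(e_\bH)$ of the invariant reduced arrays. It is indexed by certain unlabeled multigraphs $\bH$ on at most $k$ vertices, with marks $j(v)\le\Delta$ and with $j(v)\ge1$ whenever $\deg v\le1$. The basis is also orthogonal for both norms $\|\cdot\|_\varpi$, and
\[
\|e_\bH\|^2_\varpi\le\varpi(\bH)\hat w(\bH),\qquad\hat w(\bH):=s^{|E(\bH)|}\prod_v\max(r_{\deg v,j(v)},\delta).
\]

Let $f_\bH=\ev_{1/M_0}e_\bH$. By Lemma~\ref{lem-span}, $f=\sum c_{\bH\bH'}f_\bH\otimes f_{\bH'}$ with $\sum c_{\bH\bH'}^2\le C\|f\|^2$. Together with \eqref{eq-atom}, this gives the bound on $\sup|f|$. Moreover,
\[
\E_{\Pb_\xi}f=\sum c_{\bH\bH'}\mathbf G_{\bH\bH'},\qquad\text{where }\mathbf G_{\bH\bH'}=\E[\1_{\mathcal G_\xi}\,\sT^\circ f_\bH\,\sT^\circ f_{\bH'}].
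\]
It remains to bound the Hilbert-Schmidt norm of the positive semidefinite matrix $\mathbf G$.

Proposition~\ref{prop-evolution} and Lemmas~\ref{lem-transfer} and~\ref{lem-truncate} give $\mathbf G\preceq C(\xi)\,\mathrm{diag}(\varpi\hat w)$ for both choices of $\varpi$. Splitting a vector according to whether $\omega(\bH)<1$, we obtain $\mathbf G\preceq2C(\xi)\,\mathrm{diag}(\min(1,\omega)\hat w)$. So for any $\theta\in(0,1)$,
\[
\|\mathbf G\|_{\rm HS}^2\le C(\xi)\sum_\bH u(\bH),\qquad u(\bH):=\hat w(\bH)^2\omega(\bH)^\theta.
\]
The weight $u$ is multiplicative over components, so the last sum is at most $\prod_{\bH\text{ connected}}(1-u(\bH))^{-1}$.

Fix $s_1\in(s,s_*)$, and then $\theta,\eta>0$ with $s^2(2L)^\theta\le(1-\eta)^2s_1^2$. Take $\kappa<\theta/10$. By Lemma~\ref{lem-regular}, single vertices have bounded total weight. Also $u(\bH)$ is bounded away from $1$ for all connected $\bH$. It thus suffices to bound the total weight of the connected $\bH$ with $e\ge1$ edges.

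We may increase all $r_{q,j}$ to their values at $s_1$. We may also assume $r_{1,1}>0$. Otherwise $D_1$ is constant and $r_{q,j}=0$ for all $q,j\ge1$, and we raise $r_{1,1}$ to a small constant. This keeps $\Phi(s_1)$ finite, by comparison with plane trees: the equation $x=s_1^2(r_{1,1}^2+\frac x{1-x})$ has a solution in $(0,1)$ when $r_{1,1}$ is small.

First we remove $\delta$. Replace each mark with $r_{q,j}<\delta$ by $1$ at a leaf and by $0$ elsewhere. This costs a factor at most $(1+(\Delta+1)\delta^2/r_{1,1}^2)^{2e}\le(1-\eta)^{-e}$. Trees now contribute at most $\Phi(s_1)$ in total.

Any other connected $\bH$ has $t+1$ independent cycles, where $t=t(\bH)$. Cut $t+1$ edges so as to leave a spanning tree, and replace each cut edge by two pendant edges ending in leaves of mark $1$. The result is a marked tree in which the old vertices keep their degrees. Its squared weight at $s_1$ has gained the factor $(s_1^2r_{1,1}^4)^{t+1}$. For given $t$, each marked tree arises at most $(2e+1)^{2(t+1)}$ times. Since $e\le k\Delta$, these $\bH$ contribute at most
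\[
\Phi(s_1)\sum_{e\le k\Delta}(1-\eta)^e\sum_{t\ge0}(Ce^2)^{t+1}n^{-\theta t/4}=O(1).
\]
This completes the proof.\qed

\section{From polynomials to protocols}\label{sec-comm}

Fix $s<s'<s_*$ and put $\rho=\sqrt{s/s'}$. In this section $\Pb_\xi$ and $M_0$ refer to the rate $s'$. We write $\mu_u$ for the law of $\Bin(D,u)$ conditioned to be at most $\Delta$.

Let $\mathsf A_Kf(G)$ be the average of $f$ over the $K$-edge subgraphs of $G$. Define the sub-Markov operator
\[
\sH f(G)=\sum_Kb_\rho(2m,2K)\,\mathsf A_Kf(G).
\]
On a configuration model, $\sH$ has the same effect as keeping each half-edge with probability $\rho$, requiring an even total, and matching uniformly. So it maps $\CM_{\mu_u}$ to a measure bounded by $C\,\CM_{\mu_{\rho u}}$.

\begin{proposition}\label{prop-approx}
Let $\gamma>0$ be a sufficiently small constant. For every function $f$ of a multigraph with $|f|\le1$, there is a function $v$ of size at most $n^{6\gamma}$ such that
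\[
\sup|v|\le\exp(n^{6\gamma}),\qquad\|\sH^2f-v\|_{L^2(\CM_{\mu_{s'}})}\le\exp(-cn^\gamma).
\]
\end{proposition}

We first treat the matching and the degrees separately.

\begin{lemma}\label{lem-matching}
For a uniform perfect matching on $2m$ points, let $\Pi$ be the orthogonal projection onto the span of $\{x^R:|R|=\ell\}$, where $1\le\ell\le m/2$.
\begin{enumerate}
\item[(1)] If $|f|\le1$ and $K<m$, then $\|(I-\Pi)\mathsf A_Kf\|_2^2\le\exp(-\ell(m-1-K)/2m)$.
\item[(2)] We have $\Pi F=\sum_{R,R'}c_m(R,R')\,x^R\,\E[x^{R'}F]$. Here $|c_m(R,R')|\le(2m)^{2\ell}$, and $c_m(R,R')$ depends only on $m$ and the isomorphism type of $(R,R')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) List the edges $e_1,\ldots,e_m$ in random order. For $F$ with $\Pi F=0$, let $F_j=\E[F\mid e_1,\ldots,e_j]$ and $a_j=\E F_j^2$. Then $a_\ell=0$.

Given $e_1,\ldots,e_{j-2}$, the pair $(e_{j-1},e_j)$ is a uniform edge of the Kneser graph on the pairs of $2i+2$ points, where $i=m-j+1$. The eigenvalues of this graph are $\binom{2i}2$, $1$ and $1-2i$. So its normalized second eigenvalue is $\lambda_j=1/(i(2i-1))$, and $\sum_{j<m}\lambda_j<1/2$.

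Let $F'$ be the average of $F_{j-1}$ over the $j$ subsets of $\{e_1,\ldots,e_j\}$ of size $j-1$. Then $a_{j-1}=\E[F_jF']$. Hence
\[
\frac{a_{j-1}^2}{a_j}\le\E F'^2\le\frac{a_{j-1}}j+\frac{j-1}j\big((1-\lambda_j)a_{j-2}+\lambda_ja_{j-1}\big).
\]
Writing $\sigma_j=j(1-a_{j-1}/a_j)$, this says that $\sigma_j\ge(1-\lambda_j)\sigma_{j-1}$ when $a_{j-1}>0$. At the first $j$ with $a_j>0$ we have $\sigma_j=j>\ell$. Thus $a_{j-1}\le(1-\ell/2m)a_j$ for all $j<m$. Since $|\E[F\,\mathsf A_Kf]|\le\sqrt{a_K}$, the claim follows.

(2) Take for $c_m$ the pseudo-inverse of the Gram matrix $(\E[x^Rx^{R'}])$. Multiplying the Gram matrix by $(2m-1)(2m-3)\cdots(2m-4\ell+1)$ gives an integer matrix. Its nonzero eigenvalues are those of a rational equivariant operator on functions of perfect matchings. This representation of the symmetric group is multiplicity-free \cite{Thr42}, and its irreducible components are defined over the rationals. The eigenvalues are therefore rational algebraic integers, so the nonzero ones are at least $1$.
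\end{proof}

\begin{lemma}\label{lem-degrees}
Fix $u<s_*$. Let $g(y)$ be multilinear, bounded by $1$ on $\{0,1\}$-vectors, and symmetric in the slots of each vertex outside a set $I$. For every $k'\ge1$, the function $g(\rho y)$ is within $\exp(-ck'/\Delta^2)$, in $L^2(\E_{\mu_u})$, of a function of $y$ that has size at most $|I|+k'$ and is bounded by $(2n)^{k'+1}$.
\end{lemma}

\begin{proof}
Consider one vertex. Let $d\sim\mu_u$, let $X\sim\Bin(d,\rho)$, and let $h(d)=\E[g(X)\mid d]$. Conditioning on a single coin shows that $(h(d)-h(d-1))^2\le\frac\rho{1-\rho}\mathrm{Var}(g(X)\mid d)$. By Cauchy-Schwarz and Lemma~\ref{lem-regular},
\[
\mathrm{Var}\,h\le\Delta\sum_{x\ge1}\mu_u([x,\infty))(h(x)-h(x-1))^2\le C\Delta^2(\E g^2-\E h^2).
\]
Thus $(\E h)^2+(1+c/\Delta^2)\mathrm{Var}\,h\le\E g^2$.

Now fix the variables at $I$ and tensorize over the other vertices. The Efron-Stein components $h_S$ of $g(\rho y)$ satisfy $\sum_S(1+c/\Delta^2)^{|S|}\|h_S\|^2\le1$ and $|h_S|\le2^{|S|}$. Keep those with $|S|\le k'$.
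\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-approx}]
Let $\ell,k_1,k_2$ be $n^\gamma,n^{2\gamma},n^{3\gamma}$, rounded up.

\emph{Step 1: approximating $\sH f$ under $\CM_{\mu_{\rho s'}}$.} Up to a negligible event, $m\ge cn$. The values $K>(1+\rho)m/2$ have exponentially small weight. So given $y$, Lemma~\ref{lem-matching}(1) shows that $\sH f$ is within $e^{-c\ell}$ of $\Pi\sH f$.

Fix $m$ and a matching $R'$ with $\ell$ edges on occupied slots. Condition on $R'\subset G$ and on the retained part $S\subset R'$. The other retained edges form a uniform matching on a uniform set of $2(K-|S|)$ occupied slots outside $V(R')$. Such a set is obtained by $\rho$-thinning and conditioning on its size. The ratio $b_\rho(2m,2K)/b_\rho(2m-2\ell,2K-2|S|)$ is at most $n^{O(\ell)}$. Hence, on $\{|y|=2m\}$,
\[
\E[x^{R'}\sH f\mid y]=y^{V(R')}g_{m,R'}(\rho y).
\]
Here $g_{m,R'}$ is bounded by $n^{O(\ell)}$ and is symmetric at the vertices not meeting $R'$.

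Insert this in Lemma~\ref{lem-matching}(2), and apply Lemma~\ref{lem-degrees} with $k'=k_1$. Since $k_1/\Delta^2\gg\ell\log n$, we find that $\sH f$ is within $e^{-c\ell}$ of $\sum_{m_1}\1_{m=m_1}v_{m_1}$, where each $v_{m_1}$ has size at most $4\ell+k_1$. Substituting $y_h=\sum_{h'}x_{hh'}$, we can write $v_{m_1}=\sum_Rc_Rx^R$ with $|R|\le n^{2\gamma+o(1)}$ and $\sum_R|c_R|\le\exp(n^{2\gamma+o(1)})$.

\emph{Step 2: removing the dependence on $m_1$.} A second application of $\sH$ increases the error by at most a constant factor, and
\[
\sH(\1_{m=m_1}x^R)=x^R\,b_\rho(|y|,2m_1)\,\frac{(m_1)_{|R|}}{(m)_{|R|}}.
\]
On $\cW_{M_0}$, expand each factor $1/(m-i)$ in a geometric series about $m=M_0/2$, up to order $k_2$. This approximates $1/(m)_{|R|}$ within $n^{-k_2/4}$ by a polynomial in $|y|$. The polynomial has degree $n^{5\gamma+o(1)}$ and is bounded everywhere by $\exp(n^{5\gamma+o(1)})$.

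The factor $b_\rho(|y|,2m_1)$ is $g(\rho y)$ for $g=\1_{|y|=2m_1}$, and we apply Lemma~\ref{lem-degrees} to it with $k'=k_2$. Both errors are at most $\exp(-n^{3\gamma-o(1)})$, which absorbs the coefficients. The complement of $\cW_{M_0}$ is negligible, and the resulting function is bounded by $\exp(n^{6\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}(3)]
By Markov's inequality over the shared randomness, it suffices to treat deterministic protocols. Choose $\gamma<\kappa/10$, and consider protocols with at most $n^{\gamma/2}$ bits and $\Qb(\text{accept})\to0$.

The acceptance indicator is $\phi=\sum_zf_z\otimes g_z$, with at most $2^{n^{\gamma/2}+1}$ terms and $\{0,1\}$-valued factors. Let $\phi_1=(\sH^2\otimes\sH^2)\phi$, which takes values in $[0,1]$. Obtain $\phi_2$ from $\phi_1$ by replacing each $\sH^2f_z$ and $\sH^2g_z$ by its approximation from Proposition~\ref{prop-approx}.

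In $L^2(\CM_{\mu_{s'}}^{\otimes2})$ we have $\|\phi_1-\phi_2\|=o(1)$. By Lemma~\ref{lem-compare}(1) at rate $s$,
\[
\|\phi_1\|^2\le C\,\E_{\CM_{\mu_s}^{\otimes2}}\phi\le C\,\Qb(\text{accept})+o(1)=o(1).
\]
So Theorem~\ref{thm-low} gives $\E_{\Pb_\xi}\phi_2\to0$. Lemma~\ref{lem-compare}(3), the bound on $\sup|v|$, and Cauchy-Schwarz applied to each term give $\E_{\Pb_\xi}|\phi_1-\phi_2|\to0$. Hence $\E_{\Pb_\xi}\phi_1\to0$.

Finally, given $G\in\mathcal G_\xi$, hypergeometric subsampling followed by $\sH^2$ produces a subgraph that is uniform given its number $K$ of edges. Apply the local limit theorem to each of the three steps. Every $K$ with $|K-sm|\le\xi\sqrt n$ then receives weight at least $c(\xi)/\sqrt n\ge c'(\xi)b_s(m,K)$. Therefore
\[
\Pb(\text{accept})\le C(\xi)\,\E_{\Pb_\xi}\phi_1+\Pr(G\notin\mathcal G_\xi)+O(\xi^{-2}).
\]
Let $n\to\infty$, and then $\xi\to\infty$.
\end{proof}

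\appendix

\section{Supplementary Proofs}

\subsection{Proof of Lemma~\ref{lem-regular}}

Trees with one edge show that $\sum_jr_{1,j}^2<\infty$. Thus $\sT_1$ has finite Schatten $4$-norm. In orthonormal coordinates, $\sT_0$ has the entries
\[
\mathsf t(d,a)=b_s(d,a)\sqrt{\Pr(D=d)/\Pr(X_0=a)}.
\]
The entry $(d-1,a-1)$ of $\sT_1$ is $\mathsf t(d,a)\sqrt{a/(sd)}$. So on $\{a\ge sd/2,\ d\ge1\}$, the entries of $\sT_0$ are at most $\sqrt2$ times those of $\sT_1$. On $\{a<sd/2\}$ we have $\sum\mathsf t(d,a)^2\le\sum b_s(d,a)<\infty$.

The Schatten $4$-norm of a nonnegative matrix is monotone in its entries, so $\sum_jr_{0,j}^2<\infty$. In particular $\sT_0$ is compact. Equality in Jensen's inequality forces $g$ to be constant, so $r_{0,1}<1$.

The remaining claims are trivial for bounded $D$. Otherwise, the normalized indicators of $[x,\infty)$ tend weakly to zero. Compactness then gives $\Pr(X_0'\ge x\mid X_0\ge x)\to0$, where $X_0'$ is a second thinning of $D$. Since $\Pr(\Bin(d,s)\ge x)\ge1/2$ for $d\ge x/s$, we obtain
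\[
\tfrac12\Pr(D\ge x/s)\le\Pr(D\ge x/s,\ X_0\ge x)=o(\Pr(X_0\ge x))=o(\Pr(D\ge x)).
\]
So the tail of $D$ decays faster than every power. For $d<x/s$, the function $b_s(d,\cdot)$ is nonincreasing on $[x,\infty)$. Hence, for large $x$,
\[
\Pr(X_0\ge x)\le2\Pr(X_0\ge x,\ D<x/s)\le(2x/s)\Pr(X_0=x).
\]
The finitely many other values of $x$ are absorbed in $C$.\qed

\subsection{Proof of Lemma~\ref{lem-compare}}

We use the fact that $K$ uniform edges of a uniform perfect matching form a uniform matching on a uniform set of $2K$ half-edges.

(1) Up to a constant factor, $\CM_\mu$ is dominated by the following measure: draw i.i.d.\ degrees $d_i$, thin them to $a_i$, require $\sum a_i$ to be even, and match uniformly. Outside a negligible event, some $a_i$ equals $0$. Given such an $a$, the sum $\sum d_i$ is even with probability at least $c$. (If $D$ has a single parity, this holds because $n$ is even.)

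It remains to check that $b_s(2m,2K)\le Cb_s(m,K)$. This follows from $b_s(m,K)\le C/\sqrt m$ and
\[
\frac{b_s(m,K)^2}{b_s(2m,2K)}=\frac{\binom mK^2}{\binom{2m}{2K}}\ge\frac c{\sqrt m}.
\]

(2) The hypergeometric probability of keeping $K$ edges is
\[
b_s(m,K)\,\frac{b_s(N-m,M_0-K)}{b_s(N,M_0)}.
\]
On $\cW_N$ we have $m\sim N/2$, so the fraction is bounded.

(3) The event $|K-sm|>n^{0.55}$ is negligible. Off this event and on $\cW_N$, Stirling's formula shows that the hypergeometric probability and $b_s(2m,2K)$ are both of order
\[
n^{-1/2}\exp\Big(-\frac{(K-sm)^2}{s(1-s)m}\Big).
\]
Using the weights $b_s(2m,2K)$ on a parent with law $\CM_\nu$ produces a measure bounded by $C\,\CM_\mu$.\qed

\subsection{Proof of Proposition~\ref{prop-examples}}

A \emph{planted} marked tree is a rooted one with an additional stem at the root, counted in the root's degree and in the number of edges. Let $x_l$ be the sum of $w^{2l}$ over planted marked trees. Cutting an edge gives $\Phi\le x_1^2/s^2$. Conversely, suppose $r_{1,1}>0$. Attaching a leaf of mark $1$ to the stem shows that $x_1<\infty$ for $s<s_*$.

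If $r_{q,j}=\varrho^j$ for all $q,j$, then P\'olya's enumeration gives
\begin{equation}\label{eq-polya}
x_1=s^2\Big[\frac1{1-\varrho^2}\exp\Big(\sum_{l\ge1}\frac{x_l}l\Big)-1\Big].
\end{equation}

(1) Here $D_q$ has the law of $D$, and the Charlier polynomials give $r_{q,j}=s^j$. Attaching $j(v)$ new leaves to each vertex $v$ is a bijection from marked trees to unlabeled trees that are not stars. It turns $w$ into $s$ raised to the number of edges. Otter's theorem \cite{Ott48} now gives $s_*=\sqrt\alpha$.

(2) We may assume that all moments are finite, since otherwise $s_*=0$. Each $D_q$ is mixed Poisson. Given its mean, the Charlier expansion shows that $\|\sT_qg\|^2\ge s^j\|g\|^2$ for polynomials $g$ of degree at most $j$. So $r_{q,j}\ge s^j$. Linear functions give $r_{1,1}\ge\varrho:=sv/(1-s+sv)$, where $v=\mathrm{Var}(D_1)/\E D_1>1$. Lower all the $r_{q,j}$ to these bounds.

Let $z=s^2<\alpha$, and let $\mathsf r(z)=z\exp(\sum_l\mathsf r(z^l)/l)$ be the generating function of unlabeled rooted trees. By \cite{Ott48}, $\mathsf r(z)\to1$ as $z\uparrow\alpha$. We have $x_l+z^l\ge\mathsf r(z^l)$. So, as in \eqref{eq-polya}, $X=x_1+z$ satisfies
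\[
X\ge\mathsf r(z)e^{X-\mathsf r(z)}+z(\varrho^2-z)\ge X+1+\log\mathsf r(z)-\mathsf r(z)+z(\varrho^2-z).
\]
Since $\varrho>s$, this forces $X=\infty$ for $z$ slightly below $\alpha$.

(3) Each $D_q$ is negative binomial with the same $v$, and so it suffices to treat $q=0$. Let $\varrho=sv/(1-s+sv)$. Given $X_0=a$, the variable $D-a$ is negative binomial with a shape parameter linear in $a$. It follows that $\sT_0$ and $\sT_0^*$ preserve the degree of a polynomial, and multiply the leading coefficient in degree $j$ by $s^j$ and $(\varrho/s)^j$, respectively. Polynomials are dense, so $r_{0,j}=\varrho^j$.

If $x_1<\infty$, then \eqref{eq-polya} gives $s^2/(1-\varrho^2)\le(x_1+s^2)e^{-x_1}\le e^{s^2-1}$. Conversely, $\sum_lx_l/l\le x_1/(1-s^2)$. So induction on the depth shows that $x_1<\infty$ whenever $s^2/(1-\varrho^2)\le(1-s^2)/e$. When $s\to0$ and $sv\to\infty$, we have $s^2/(1-\varrho^2)\sim s^3v/2$. The claim follows.

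(4) If $D$ is constant, then $r_{1,j}=0$ for $j\ge1$, so $\Phi=0$. If $D_1$ is not constant, an indicator test function shows that $r_{1,1}\to1$ as $s\to1$. We may assume $\beta_3<\infty$, so that $r_{3,0}=1$. There are exponentially many trees with all degrees in $\{1,3\}$. Marking their leaves $1$ and their other vertices $0$ shows that $\Phi(s)=\infty$ for $s$ near $1$.\qed

\subsection{Proof of Proposition~\ref{prop-gap}}

By Lemma~\ref{lem-regular} and Theorem~\ref{MAIN}(1), we may assume that all moments are finite. As in \cite{DD23}, we search for a dense common subgraph.

Under $\Pb$, the common edges form a bond percolation of $G$ with probability $s^2$. Let $g$ be the generating function of $\Bin(D,s^2)$. By assumption $g''(1)>g'(1)$. By \cite{Jan09}, the largest component has $n(1-g(\zeta))+o_P(n)$ vertices and $ng'(1)(1-\zeta^2)/2+o_P(n)$ edges, where $\zeta\in[0,1)$ solves $g'(\zeta)=g'(1)\zeta$. Since $g'$ is strictly convex, the trapezoid rule shows that the edges exceed the vertices by $\epsilon n$, for some $\epsilon>0$.

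Under $\Qb$, condition on $A$ and on the parent degrees $d_i$ of $B$. With high probability, $A$ has $e^{O(n)}$ subgraphs, $\prod_id_i!=e^{O(n)}$, and $\sum_id_i\ge cn$. A given subgraph with $v$ vertices and $e$ edges then embeds in the parent of $B$ with probability at most $n^v(C/n)^e\prod_id_i!$. So a common subgraph with $e\ge v+\epsilon n$ exists with probability at most $e^{O(n)}n^{-\epsilon n}+o(1)=o(1)$.\qed

\small
\begin{thebibliography}{MWXY24}

\bibitem[AL20]{AL20} V. L. Alev and L. C. Lau. Improved analysis of higher order random walks and applications. In \emph{STOC}, 2020.

\bibitem[BR19]{BR19} A. D. Barbour and A. R\"ollin. Central limit theorems in the configuration model. \emph{Annals of Applied Probability}, 29(2), 2019.

\bibitem[BHJK25]{BHJK25} R.-D. Buhai, J.-T. Hsieh, A. Jain, and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. In \emph{FOCS}, 2025.

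\bibitem[CGGV25]{CGGV25} A. Carpentier, S. M. Giancola, C. Giraud, and N. Verzelen. Low-degree lower bounds via almost orthonormal bases. arXiv preprint, 2025.

\bibitem[CDGL24]{CDGL24} G. Chen, J. Ding, S. Gong, and Z. Li. A computational transition for detecting correlated stochastic block models by low-degree polynomials. arXiv:2409.00966.

\bibitem[CDGL25]{CDGL25} G. Chen, J. Ding, S. Gong, and Z. Li. Detecting correlation efficiently in stochastic block models: breaking Otter's threshold in the entire supercritical regime. arXiv:2503.06464.

\bibitem[DD23]{DD23} J. Ding and H. Du. Detection threshold for correlated \ER graphs via densest subgraph. \emph{IEEE Transactions on Information Theory}, 69(8):5289--5298, 2023.

\bibitem[DDL23]{DDL23} J. Ding, H. Du, and Z. Li. Low-degree hardness of detection for correlated \ER graphs. arXiv:2311.15931.

\bibitem[Fen25]{Feng25} C. Feng. Strong detection threshold for correlated \ER graphs with constant average degree. arXiv:2506.12752.

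\bibitem[GMS24]{GMS24} L. Ganassali, L. Massouli\'e, and G. Semerjian. Statistical limits of correlation detection in trees. \emph{Annals of Applied Probability}, 34(4):3701--3734, 2024.

\bibitem[GKK+07]{GKK07} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. In \emph{STOC}, 2007.

\bibitem[HLPS19]{HLPS19} U. Hadar, J. Liu, Y. Polyanskiy, and O. Shayevitz. Communication complexity of estimating correlations. In \emph{STOC}, 2019.

\bibitem[Hop18]{Hop18} S. B. Hopkins. Statistical inference and the sum of squares method. PhD thesis, Cornell University, 2018.

\bibitem[HJLL26]{HJLL26} D. Huang, A. Jiao, S. Li, and Z. Li. Graph matching in random geometric graphs I: efficient algorithms. arXiv:2610.16675.

\bibitem[Jan09]{Jan09} S. Janson. On percolation in random graphs with given vertex degrees. \emph{Electronic Journal of Probability}, 14:86--118, 2009.

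\bibitem[KO20]{KO20} T. Kaufman and I. Oppenheim. High order random walks: beyond spectral gap. \emph{Combinatorica}, 40:245--281, 2020.

\bibitem[KMW24]{KMW24} D. Kunisky, C. Moore, and A. S. Wein. Tensor cumulants for statistical inference on invariant distributions. In \emph{FOCS}, 2024.

\bibitem[Li25]{Li25} Z. Li. Computational lower bounds for correlated random graphs via algorithmic contiguity. arXiv:2502.09832.

\bibitem[MWXY23]{MWXY23} C. Mao, Y. Wu, J. Xu, and S. H. Yu. Random graph matching at Otter's threshold via counting chandeliers. In \emph{STOC}, 2023.

\bibitem[MWXY24]{MWXY24} C. Mao, Y. Wu, J. Xu, and S. H. Yu. Testing network correlation efficiently via counting trees. \emph{Annals of Statistics}, 52(6):2483--2505, 2024.

\bibitem[Ott48]{Ott48} R. Otter. The number of trees. \emph{Annals of Mathematics}, 49(3):583--599, 1948.

\bibitem[PG11]{PG11} P. Pedarsani and M. Grossglauser. On the privacy of anonymized networks. In \emph{KDD}, 2011.

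\bibitem[Thr42]{Thr42} R. M. Thrall. On symmetrized Kronecker powers and the structure of the free Lie ring. \emph{American Journal of Mathematics}, 64:371--388, 1942.

\bibitem[Vas26]{Vas26} L. Vassaux. Graph alignment in sparse inhomogeneous models via self-overlap. arXiv:2607.14948.

\bibitem[WXY23]{WXY23} Y. Wu, J. Xu, and S. H. Yu. Testing correlation of unlabeled random graphs. \emph{Annals of Applied Probability}, 33(4):2519--2558, 2023.

\bibitem[YXL21]{YXL21} L. Yu, J. Xu, and X. Lin. The power of $D$-hops in matching power-law graphs. \emph{Proceedings of the ACM on Measurement and Analysis of Computing Systems}, 5(2), 2021.

\bibitem[Yu26]{Yu26} X. Yu. Analysis of polynomial threshold functions on random regular graphs: computational complexity of detecting noisy random lifts. arXiv:2608.28539.

\end{thebibliography}
\end{document}
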